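\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks, citecolor=blue, linkcolor=red]{hyperref}

\numberwithin{equation}{section}

\newcommand{\Sph}{\mathbb S}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\gt}{\widetilde{g}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Myers and Bishop theorems for the $Q$-curvature]{Myers and Bishop theorems for the $Q$-curvature of three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete three-manifold with nonnegative scalar curvature and nonnegative $Q$-curvature is flat or compact. If the $Q$-curvature is at least that of the unit sphere, then the volume is at most that of the unit sphere, with equality only for the sphere. No bound on the Ricci curvature is assumed. The proofs rest on a Bonnet--Myers type result which does not require uniform positivity and on a weighted form of Bray's volume comparison.
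\end{abstract}

\maketitle

\centerline{\bf AMS subject classification: 53C21, 53C18, 53C24}

\section{Introduction}

Can a lower bound on a scalar invariant force a complete manifold to be closed, and can it control its volume? For the scalar curvature $R$ the answer is negative in every dimension $n\geq3$, because of the cylinder $\Sph^{n-1}\times\RR$. The next natural candidate is Branson's $Q$-curvature \cite{bra},
$$
Q:=-\Delta J-2|A|^2+\frac n2J^2,\qquad J:=\frac{R}{2(n-1)},\quad A:=\frac{\Ric-Jg}{n-2},
$$
which equals $n(n^2-4)/8$ on the unit sphere. It has the same value on the hyperbolic space, so some lower bound on $R$ has to be added. One is led to the following problem.

\medskip

\noindent{\bf (P)} \emph{Let $(M^n,g)$ be complete, with $R\geq0$ and $Q\geq n(^{\phantom{}}n^2-4)/8$. Is $M^n$ closed, and is $\Vol(M^n,g)\leq\Vol(\Sph^n)$?}

\medskip

For $n\geq5$ both answers are negative. Indeed, $\Sph^{n-1}\times\RR$ has $Q=n^2(n-4)/8>0$, and it has closed quotients of arbitrarily large volume. For $n=4$ both are affirmative. Compactness was recently proved by Jiang, Li and Wang \cite{jlw1}, and the volume bound then follows from an inequality of Gursky \cite{gur} (see \cite[Section 5]{jlw2}). To our knowledge the case $n=3$ has remained open. The volume bound is known for metrics close to the round one, by Lin and Yuan \cite{ly}, and under an additional, sufficiently large, positive lower bound on the Ricci curvature \cite[Theorem 5.1]{jlw2}.

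We settle (P) for $n=3$. We first state two comparison results and then apply them to the $Q$-curvature. All manifolds are smooth, connected and without boundary.

\subsection{A Bonnet--Myers type result without uniform positivity}
Let $(M^3,g)$ be complete, and let $u$ be a smooth positive function such that
\begin{equation}\label{unif}
\Ric-k\frac{\Delta u}{u}\,g\geq2\lambda g
\end{equation}
for some $0<k<2$ and $\lambda>0$. It is known that $M^3$ is then closed and
\begin{equation}\label{diam}
\diam(M^3,g)\leq\frac{\pi}{\sqrt\lambda}.
\end{equation}
This goes back to Shen and Ye \cite{sy}; it is also the case $n=3$, $\alpha=\beta=\gamma=0$ of \cite[Theorem 1.1]{cr}. Our first result allows the right-hand side of \eqref{unif} to tend to zero at infinity, provided it dominates a power of $u$.

\begin{theorem}\label{t-BM}
Let $(M^3,g)$ be a complete Riemannian manifold and let $u\in C^\infty(M)$ be positive. Assume that
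\begin{equation}\label{hBM}
\Ric-k\frac{\Delta u}{u}\,g\geq\eps u^{\sigma}g\quad\text{in }M,
\end{equation}
where $\eps>0$, $0<k<2$ and $0\leq\sigma<2\sqrt{k(2-k)}$. Then $M^3$ is closed and has finite fundamental group.
\end{theorem}

For $k=1$ the range is $\sigma<2$, and this is optimal up to the endpoint. In fact, for $\sigma>2$ the function $u=(1+|x|^2)^{-1/\sigma}$ satisfies \eqref{hBM} on $\RR^3$ with $k=1$ and $\eps=\frac2\sigma(1-\frac2\sigma)$.

The proof uses the second variation of length in the metric $u^{2k}g$, as in \cite{fis,sy,enr,cr}. The additional observation is that the gradient term in the resulting inequality prevents $u$ from decaying quickly along a minimizing geodesic.

\subsection{A Bray type result}
Bray \cite{bray} proved that there is $\eps_0<1$ such that every closed three-manifold with $R\geq6$ and $\Ric\geq2\eps_0g$ has volume at most $\Vol(\Sph^3)=2\pi^2$. Gursky and Viaclovsky \cite{gv} used this to obtain a sharp volume bound in terms of the $\sigma_2$-curvature. The $Q$-curvature contains the term $\Delta R$, and we have no pointwise Ricci bound at our disposal. We therefore need the following variant.

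\begin{theorem}\label{t-vol}
Let $(M^3,g)$ be a closed Riemannian manifold with $R\geq6$. Assume that there exists $w\in C^\infty(M)$ such that
\begin{equation}\label{hvol}
\Ric+\nabla^2w-(\Delta w)g-dw\otimes dw\geq\frac32\,g\quad\text{in }M.
\end{equation}
Then $\Vol(M^3,g)\leq2\pi^2$.
\end{theorem}

The proof follows Bray's method, which is based on the isoperimetric profile. We have not tried to optimize the constant $3/2$.

\subsection{Application to the $Q$-curvature}
In dimension three
$$
Q=-\frac14\Delta R-2|\Ric|^2+\frac{23}{32}R^2,
$$
and a metric of constant sectional curvature $\pm\kappa$ has $R=\pm6\kappa$ and $Q=\frac{15}{8}\kappa^2$. Our compactness result reads as follows.

\begin{theorem}\label{t-main}
Let $(M^3,g)$ be a complete Riemannian manifold such that
$$
Q\geq\frac{15}{8}\kappa^2\qquad\text{and}\qquad R\geq-6\kappa
$$
for some constant $\kappa\geq0$. Then one of the following holds:
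\begin{itemize}
\item[$a)$] $g$ has constant sectional curvature $-\kappa$;
\item[$b)$] $M^3$ is closed and diffeomorphic to a spherical space form, $R>0$ and $R\geq6\kappa$.
\end{itemize}
\end{theorem}

The bound on $R$ cannot be lowered, as the hyperbolic spaces of curvature less than $-\kappa$ show. For $\kappa>0$ this is the three-dimensional counterpart of \cite[Theorem 1.1]{jlw1}. If $M^3$ is already known to be closed and $R>0$, the topological conclusion also follows from the sphere theorems in \cite{cd,glw}.

The case $\kappa=0$ requires no uniform positivity at all.

\begin{corollary}\label{c-flat}
A complete noncompact three-manifold with $R\geq0$ and $Q\geq0$ is flat.
\end{corollary}

This is special to dimension three, since $\Sph^{n-1}\times\RR$ has $R>0$ and $Q\geq0$ for every $n\geq4$. Our second application is the sharp volume bound.

\begin{theorem}\label{t-main2}
Let $(M^3,g)$ be a complete Riemannian manifold with $Q\geq\frac{15}{8}$ and $R>-6$. Then $M^3$ is closed, $R\geq6$ and
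\begin{equation}\label{vol}
\Vol(M^3,g)\leq\int_M\Big(\frac R6\Big)^{3/4}dV_g\leq\frac{2\pi^2}{|\pi_1(M)|}.
\end{equation}
The volume equals $2\pi^2/|\pi_1(M)|$ if and only if $g$ has constant sectional curvature one. Moreover,
\begin{equation}\label{diamQ}
\diam(M^3,g)\leq\Big(\frac{32}{27}\Big)^{1/4}\pi<1.05\,\pi.
\end{equation}
\end{theorem}

Thus (P) has an affirmative answer exactly for $n=3$ and $n=4$. We do not know whether \eqref{diamQ} holds with $\pi$ on the right-hand side.

In both proofs the conformal factor is built from the scalar curvature. This device was used by Catino, Mastrolia and Monticelli \cite{cmm} for critical metrics of quadratic curvature functionals.

\section{A Bonnet--Myers type result: proof of Theorem \ref{t-BM}}

We start with the second variation inequality of \cite{sy,enr,cr}, whose proof is short in dimension three.

\begin{lemma}\label{l-2nd}
Let $u$ be a smooth positive function on $(M^3,g)$ and let $k>0$. Let $\gamma:[0,l]\to M$ be a minimizing geodesic of $\gt=u^{2k}g$, parametrized by $g$-arc length $s$. Then
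\begin{equation}\label{2nd}
2\int_0^l(\psi')^2\,ds\geq\int_0^l\Big[\Ric(\gamma',\gamma')-k\frac{\Delta u}{u}+\frac{k(2-k)}{2}\big((\log u)'\big)^2\Big]\psi^2\,ds
\end{equation}
for every Lipschitz function $\psi$ with $\psi(0)=\psi(l)=0$. Here primes denote derivatives along $\gamma$.
\end{lemma}

\begin{proof}
Set $w=k\log u$, so that $\gt=e^{2w}g$ and
\begin{equation}\label{confRic}
\widetilde{\Ric}=\Ric-\nabla^2w+dw\otimes dw-(\Delta w+|\nabla w|^2)g.
\end{equation}
The geodesic equation for $\gt$ is $\nabla_{\gamma'}\gamma'=\nabla w-w'\gamma'$. Hence
$$
\nabla^2w(\gamma',\gamma')=w''-|\nabla w|^2+(w')^2,
$$
and \eqref{confRic} gives $\widetilde{\Ric}(\gamma',\gamma')=\Ric(\gamma',\gamma')-w''-\Delta w$. The $\gt$-arc length element is $e^w ds$. The second variation formula, summed over two $\gt$-parallel orthonormal normal fields, therefore yields
$$
\int_0^l e^{-w}\Big[2(\varphi')^2-\big(\Ric(\gamma',\gamma')-w''-\Delta w\big)\varphi^2\Big]ds\geq0
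$$
whenever $\varphi(0)=\varphi(l)=0$. We take $\varphi=e^{w/2}\psi$. The terms $2w'\psi\psi'+w''\psi^2=(w'\psi^2)'$ integrate to zero, and we are left with
$$
2\int_0^l(\psi')^2\,ds\geq\int_0^l\Big[\Ric(\gamma',\gamma')-\Delta w-\frac12(w')^2\Big]\psi^2\,ds.
$$
Since $-\Delta w=-k\,\Delta u/u+k|\nabla\log u|^2$, we obtain \eqref{2nd}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-BM}]
Set
$$
c=\frac{k(2-k)}{2}>0,\qquad\theta=\frac{\sigma}{\sqrt{2c}}\in[0,2).
$$
Suppose that $M$ is noncompact, and fix $o\in M$ and $\rho>2$. The closed $g$-ball $\overline B_\rho(o)$ is compact and has nonempty boundary. As in \cite{fis}, we choose a curve $\gamma$ of least $\gt$-length among those joining $o$ to $\partial B_\rho(o)$ inside $\overline B_\rho(o)$. Every curve in $M$ with the same endpoints as $\gamma$ has an initial arc in this class. Hence $\gamma$ is a minimizing $\gt$-geodesic. Its $g$-length satisfies $l\geq\rho$.

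Let $f(s)=\log u(\gamma(s))$. For $1\leq T\leq l/2$ we use the test function
$$
\psi(s)=\begin{cases}
s&\text{on }[0,1],\\
\sqrt s&\text{on }[1,T],\\
\sqrt T\,(2-s/T)&\text{on }[T,2T],\\
0&\text{on }[2T,l],
\end{cases}
$$
for which $\int_0^l(\psi')^2ds=2+\frac14\log T$. From \eqref{2nd} and \eqref{hBM} we get
\begin{equation}\label{key}
\int_1^Ts\,\big[c(f')^2+\eps e^{\sigma f}\big]\,ds\leq4+\frac12\log T.
\end{equation}
Keeping only the first term on the left and using the Cauchy--Schwarz inequality, we find
$$
|f(T)-f(1)|^2\leq\log T\int_1^Ts(f')^2\,ds\leq\frac{(\log T)(\log T+8)}{2c}\leq\frac{(\log T+4)^2}{2c}.
$$
This holds for every $T\in[1,l/2]$. Consequently
$$
e^{\sigma f(s)}\geq\mu\,s^{-\theta}\quad\text{on }[1,l/2],\qquad\text{where }\ \mu:=e^{-4\theta}\min_{\overline B_1(o)}u^\sigma>0.
$$
We now keep only the second term in \eqref{key} and take $T=\rho/2$. This gives
$$
\eps\mu\,\frac{(\rho/2)^{2-\theta}-1}{2-\theta}\leq4+\frac12\log\frac\rho2.
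$$
Since $\theta<2$ and $\mu$ does not depend on $\rho$, this is false for large $\rho$. Hence $M$ is closed.

The assumptions lift to the universal cover, which is therefore closed as well. Thus $\pi_1(M)$ is finite.
\end{proof}

\section{A Bray type result: proof of Theorem \ref{t-vol}}

Throughout this section $(M^3,g)$ satisfies the assumptions of Theorem \ref{t-vol}. Let $V=\Vol(M,g)$ and let $I:[0,V]\to[0,\infty)$ be the isoperimetric profile, that is, $I(v)$ is the least boundary area of a region of volume $v$.

We use the following standard facts (see \cite{bp,bray,mj}). The function $I$ is continuous, is positive on $(0,V)$, and satisfies $I(v)=I(V-v)$ and $I(v)\leq Cv^{2/3}$. For every $v\in(0,V)$ there is a minimizing region. Its boundary is a smooth closed embedded surface of constant mean curvature, stable under volume preserving variations.

\begin{lemma}\label{l-prof}
The function $I$ is strictly concave. At almost every point of $(0,V)$ it satisfies
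\begin{equation}\label{odes}
I''\leq-\frac{6+(I')^2}{4I}\qquad\text{and}\qquad I''\leq\frac{4\pi}{I^2}-\frac{12+3(I')^2}{4I}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $v\in(0,V)$ and let $\Sigma$ be the boundary of a minimizing region of volume $v$. Denote by $\nu$ its outer unit normal, by $h$ its second fundamental form and by $H=\mathrm{div}_\Sigma\nu$ its mean curvature. Set $q=\Ric(\nu,\nu)+|h|^2$.

Along $\Sigma$ we have $\Delta w-\nabla^2w(\nu,\nu)=\Delta_\Sigma w+H\partial_\nu w$. So \eqref{hvol} gives
$$
\Ric(\nu,\nu)\geq\frac32+\Delta_\Sigma w+H\partial_\nu w+(\partial_\nu w)^2\geq\frac32+\Delta_\Sigma w-\frac{H^2}{4}.
$$
As $|h|^2\geq H^2/2$, every component $\Sigma'$ of $\Sigma$ satisfies
\begin{equation}\label{q1}
\int_{\Sigma'}q\geq\frac{6+H^2}{4}\,|\Sigma'|>0.
\end{equation}
Stability means that $\int_\Sigma(|\nabla_\Sigma\varphi|^2-q\varphi^2)\geq0$ whenever $\int_\Sigma\varphi=0$. If $\Sigma$ were disconnected, a nonzero locally constant $\varphi$ with zero mean would contradict \eqref{q1}. Hence $\Sigma$ is connected, and its Gauss curvature $K$ satisfies $\int_\Sigma K\leq4\pi$. By the Gauss equation,
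$$
q=\frac R2-K+\frac{H^2+|h|^2}{2}\geq3-K+\frac34H^2,
$$
and therefore
\begin{equation}\label{q2}
\int_\Sigma q\geq\frac{12+3H^2}{4}\,|\Sigma|-4\pi.
\end{equation}

Let $\mathcal A$ be the area of the surfaces parallel to $\Sigma$, regarded as a function of the enclosed volume. Near $v$ it is smooth and $\mathcal A\geq I$. The first and second variation formulas give
$$
\mathcal A(v)=I(v),\qquad\mathcal A'(v)=H,\qquad\mathcal A''(v)=-\frac{1}{I(v)^2}\int_\Sigma q<0.
$$
Since $v$ is arbitrary, the difference between $I$ and an affine function never has a local minimum in $(0,V)$. Thus $I$ is strictly concave. In particular it has a second order Taylor expansion at almost every $v$. At such a point $I'(v)=H$ and $I''(v)\leq\mathcal A''(v)$, so \eqref{odes} follows from \eqref{q1} and \eqref{q2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-vol}]
By strict concavity and symmetry, the right derivative $I'$ is positive and decreasing on $(0,V/2)$. On this interval we consider
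$$
F=I^{1/2}\big(6+(I')^2\big),\qquad m=I^{1/2}\big(16\pi-4I-I(I')^2\big).
$$
Both functions have locally bounded variation. By \eqref{odes}, almost everywhere
$$
F'=2I^{1/2}I'\Big[I''+\frac{6+(I')^2}{4I}\Big]\leq0,\qquad
m'=2I^{3/2}I'\Big[\frac{4\pi}{I^2}-\frac{12+3(I')^2}{4I}-I''\Big]\geq0.
$$
The singular parts of their distributional derivatives have the same signs, because $I$ is locally Lipschitz and $(I')^2$ is decreasing. Hence $F$ is nonincreasing and $m$ is nondecreasing.

Concavity gives $I'(v)\leq I(v)/v$. Therefore $I^{3/2}(I')^2\leq I^{7/2}v^{-2}=O(v^{1/3})$, and $m(v)\to0$ as $v\to0$. Setting $a=I(V/2)$ and comparing with the limits at $V/2$, we obtain
\begin{equation}\label{Fm}
F\geq6a^{1/2},\qquad0\leq m\leq a^{1/2}(16\pi-4a)\qquad\text{on }(0,V/2).
\end{equation}
In particular $a\leq4\pi$, and we may write
$$
a=\frac{4\pi}{1+\delta}\qquad\text{with }\delta\geq0.
$$

The map $v\mapsto x=\sqrt{I(v)/a}$ is a locally bi-Lipschitz bijection from $(0,V/2)$ onto $(0,1)$, with $dv=2ax\,dx/I'$. Thus
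\begin{equation}\label{Vint}
V=2a\int_0^1\frac{x^2\,\Theta(x)}{\sqrt{1-x^2}}\,dx,\qquad\text{where }\ \Theta:=\frac{2\sqrt{1-x^2}}{x\,I'}.
\end{equation}
In terms of $x$, the bounds \eqref{Fm} give
$$
(I')^2\geq\frac{6(1-x)}{x},\qquad x^2(I')^2\geq4(1-x^2)(1-\tau),\qquad\text{where }\ \tau:=\frac{\delta}{x(1+x)}.
$$
Hence
\begin{equation}\label{Theta}
\Theta\leq\sqrt{\frac{2(1+x)}{3x}}\ \ \text{ on }(0,1),\qquad\Theta\leq\frac{1}{\sqrt{1-\tau}}\ \ \text{ where }\tau<1.
\end{equation}

We claim that, for all $x\in(0,1)$,
\begin{equation}\label{claim}
\frac{x^2\,\Theta}{\sqrt{1-x^2}}\leq\frac{x^2}{\sqrt{1-x^2}}\Big(1+\frac43\tau\Big)+\frac{1}{100}\,\mathbf 1_{\{x<4\delta/3\}}.
\end{equation}
Suppose first that $\tau\leq3/4$. The convex function $(1-\tau)^{-1/2}$ agrees with $1+\frac43\tau$ at $\tau=0$ and at $\tau=3/4$. So \eqref{claim} follows from the second bound in \eqref{Theta}.

Suppose now that $\tau>3/4$. Then $1+\frac43\tau>2$ and $x<4\delta/3$. If $x\geq1/5$, the first bound in \eqref{Theta} gives $\Theta\leq2$, which suffices. If $x<1/5$, the same bound gives
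$$
x^2\Theta-2x^2\leq\sqrt{\tfrac45}\,x^{3/2}-2x^2\leq\frac{27}{3200},
$$
the maximum of the middle expression being attained at $x=9/80$. In this case $(1-x^2)^{-1/2}<5/\sqrt{24}$, and $\frac{27}{3200}\cdot\frac{5}{\sqrt{24}}<\frac1{100}$. This proves \eqref{claim}.

Finally, we have
$$
\int_0^1\frac{x^2\,dx}{\sqrt{1-x^2}}=\frac\pi4,\qquad\int_0^1\frac{x\,dx}{(1+x)\sqrt{1-x^2}}=\frac\pi2-1,
$$
and $\frac43\big(\frac\pi2-1+\frac1{100}\big)<0.78<\frac\pi4$. Inserting \eqref{claim} in \eqref{Vint}, we conclude that
$$
V\leq\frac{8\pi}{1+\delta}\Big[\frac\pi4+\frac{4\delta}{3}\Big(\frac\pi2-1+\frac1{100}\Big)\Big]\leq\frac{8\pi}{1+\delta}\cdot\frac\pi4\,(1+\delta)=2\pi^2.
$$
\end{proof}

\section{Application to the $Q$-curvature}

It remains to prove Theorems \ref{t-main} and \ref{t-main2} and Corollary \ref{c-flat}. Let $E=\Ric-\frac R3g$. Since $|\Ric|^2=|E|^2+\frac13R^2$, the definition of $Q$ can be written as
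\begin{equation}\label{eqR}
-\Delta R=4Q+8|E|^2-\frac{5}{24}R^2.
\end{equation}
The term $8|E|^2$ compensates for the negative part of the Ricci tensor, through the following elementary estimate.

\begin{lemma}\label{l-alg}
On any $(M^3,g)$, for every $k>0$ and every positive function $u$,
$$
\Ric+\frac{8k|E|^2}{u}\,g\geq\Big(\frac R3-\frac{u}{48k}\Big)g.
$$
\end{lemma}

\begin{proof}
Since $E$ is trace free, its eigenvalues are at least $-\sqrt{2/3}\,|E|$. By Young's inequality, $\sqrt{2/3}\,|E|\leq\frac{8k|E|^2}{u}+\frac{u}{48k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Let $u=R+6\kappa\geq0$. From \eqref{eqR} and the bound on $Q$,
\begin{equation}\label{equ}
-\Delta u\geq8|E|^2+\frac5{24}\big(36\kappa^2-R^2\big)=8|E|^2+\frac5{24}\,u\,(12\kappa-u).
\end{equation}
In particular $\Delta u\leq\frac5{24}u^2$. By the strong maximum principle, either $u\equiv0$ or $u>0$. If $u\equiv0$, then \eqref{equ} gives $E\equiv0$, and we are in case $a)$.

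If $u>0$, then \eqref{equ} and Lemma \ref{l-alg} with $k=1$ give
$$
\Ric-\frac{\Delta u}{u}\,g\geq\Big(\frac u3-2\kappa-\frac u{48}+\frac52\kappa-\frac{5}{24}u\Big)g=\Big(\frac\kappa2+\frac5{48}u\Big)g.
$$
Thus Theorem \ref{t-BM} applies with $k=\sigma=1$ and $\eps=5/48$. It follows that $M$ is closed and $\pi_1(M)$ is finite. By Perelman's work \cite{per}, a closed three-manifold with finite fundamental group is diffeomorphic to a spherical space form.

At a minimum point of $u$, inequality \eqref{equ} forces $u\geq12\kappa$. Hence $R\geq6\kappa$ on $M$. This shows that $R>0$ if $\kappa>0$, while for $\kappa=0$ we have $R=u>0$. We are therefore in case $b)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-flat}]
Apply Theorem \ref{t-main} with $\kappa=0$. Case $b)$ is excluded because $M$ is noncompact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main2}]
Since $R>-6$, case $b)$ of Theorem \ref{t-main} holds with $\kappa=1$. So $M$ is closed, $\pi_1(M)$ is finite and $R\geq6$. This gives the first inequality in \eqref{vol}. By \eqref{eqR},
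\begin{equation}\label{super}
-\frac{\Delta R}{R}\geq\frac{15}{2R}+\frac{8|E|^2}{R}-\frac5{24}R.
\end{equation}
Combining this with Lemma \ref{l-alg}, applied to the function $R$, we obtain for every $k>0$
\begin{equation}\label{spec}
\Ric-k\frac{\Delta R}{R}\,g\geq\Big[\Big(\frac13-\frac1{48k}-\frac{5k}{24}\Big)R+\frac{15k}{2R}\Big]g.
\end{equation}
For $k=4/5$ the bracket equals $\frac9{64}R+\frac6R\geq2\sqrt{27/32}$. Hence \eqref{unif} holds with $\lambda=\sqrt{27/32}$, and \eqref{diamQ} follows from \eqref{diam}.

To estimate the volume, we set
$$
u=\frac R6\geq1,\qquad w=\frac14\log u,\qquad\gt=e^{2w}g=u^{1/2}g,
$$
and we check that $\gt$ and $w$ satisfy the assumptions of Theorem \ref{t-vol}. Note that
\begin{equation}\label{lapw}
\Delta w=\frac{\Delta R}{4R}-4|\nabla w|^2.
\end{equation}

Tracing \eqref{confRic} and using \eqref{lapw} and \eqref{super}, we get
$$
\widetilde R=u^{-1/2}\big(R-4\Delta w-2|\nabla w|^2\big)\geq u^{-1/2}\Big(R-\frac{\Delta R}{R}\Big)\geq\frac{19}{4}u^{1/2}+\frac54u^{-3/2}.
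$$
By the arithmetic--geometric mean inequality with weights $\frac{19}{24}$ and $\frac5{24}$, the last expression is at least $6u^{1/12}$. Hence $\widetilde R\geq6$.

Next, we have
$$
\widetilde\nabla^2w=\nabla^2w-2\,dw\otimes dw+|\nabla w|^2g,\qquad(\widetilde\Delta w)\,\gt=\big(\Delta w+|\nabla w|^2\big)g.
$$
We combine these identities with \eqref{confRic}, \eqref{lapw} and the case $k=1/2$ of \eqref{spec}:
\begin{align*}
\widetilde{\Ric}+\widetilde\nabla^2w-(\widetilde\Delta w)\,\gt-dw\otimes dw
&=\Ric-\big(2\Delta w+|\nabla w|^2\big)g-2\,dw\otimes dw\\
&=\Ric-\frac{\Delta R}{2R}\,g+7|\nabla w|^2g-2\,dw\otimes dw\\
&\geq\Big(\frac{3}{16}R+\frac{15}{4R}\Big)g\\
&=\Big(\frac98u^{1/2}+\frac58u^{-3/2}\Big)\gt\ \geq\ \frac32\,\gt.
\end{align*}
In the last step we used $\frac34u^{1/2}+\frac14u^{-3/2}\geq1$.

Both inequalities lift to the universal cover of $(M,\gt)$, which is closed. Applying Theorem \ref{t-vol} there, we find
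$$
|\pi_1(M)|\int_Mu^{3/4}\,dV_g=|\pi_1(M)|\,\Vol(M,\gt)\leq2\pi^2.
$$
This is the second inequality in \eqref{vol}.

If $\Vol(M,g)=2\pi^2/|\pi_1(M)|$, then the first inequality in \eqref{vol} is an equality, so $R\equiv6$. Then \eqref{super} gives $E\equiv0$, and $g$ has constant sectional curvature one. Conversely, such a metric is covered by the unit sphere and has volume $2\pi^2/|\pi_1(M)|$.
\end{proof}

\begin{remark}
Inequality \eqref{spec} with $k=4/5$ can also be inserted in the spectral Bishop theorem of Antonelli and Xu \cite{ax}. This only gives $\Vol(M,g)\leq(32/27)^{3/4}\,2\pi^2$, because Lemma \ref{l-alg} is strict on the round sphere. The proof above loses nothing, since the bound $\widetilde R\geq6$ is an equality there.
\end{remark}

\end{document}
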